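\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Pg}{\mathbb P_g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}

\begin{center}{\Large\bf The optimal error term in the fundamental lemma\\[1mm] of the sieve}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}
\noindent We determine the rate of decay of the best possible error term in the fundamental lemma of sieve theory, uniformly in the dimension. Let $F_\kappa(s)$ and $f_\kappa(s)$ be the optimal upper and lower bound sieve functions in dimension $\kappa\ge1$, and let $I_0(u)=\sup_{w\ge0}\big(uw-2\int_0^1\sinh(wt)\,dt/t\big)$. We prove that, for all $s\ge2\kappa$, both $F_\kappa(s)-1$ and $1-f_\kappa(s)$ are equal to $\exp\big(-\kappa I_0(s/\kappa)+O(\min\{\kappa,\sqrt s\}\log s)\big)$. In large dimension, this error is exponentially smaller than that of Selberg's sieve for every fixed ratio $s/\kappa>2$. We treat sieve weights as expansions in spatial falling factorials, and we evaluate such expansions at negative points and at complex intensities. The same method gives the optimal rate in the Kubilius model, where exponential decay begins at $s=3\kappa$. It also shows that the largest error which $k$-wise independence allows in the probability of a union is $\phi^{-k}$ up to a power of $k$, where $\phi$ is the golden ratio.
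}

\section{Introduction}

The inclusion--exclusion principle writes the indicator that none of several events occurs as $\sum_k(-1)^k(n)_k/k!$. Here $n$ is the number of the events that do occur and $(n)_k=n(n-1)\dotsm(n-k+1)$ is the falling factorial. Truncating the series gives Bonferroni's inequalities, which need only the probabilities of small intersections. In sieve theory, the events are divisibility by primes, and an intersection is small when the product of the primes is small. It then matters which primes divide an integer, so the number $n$ has to be replaced with a configuration of primes.

We recall the standard setting, see e.g.\ \cite{DH,FI,Selberg}. Let $g$ be a multiplicative function with $0\le g(p)<1$, and put $P(z)=\prod_{p<z}p$ and $V=\prod_{p<z}(1-g(p))$. We write $g\in\cG(\kappa,K)$, and say that $g$ has {\it dimension} $\kappa$, if
\begin{equation}\label{dim}
\prod_{z_1\le p<z_2}(1-g(p))^{-1}\le\Big(\frac{\log z_2}{\log z_1}\Big)^{\kappa}\Big(1+\frac K{\log z_1}\Big),\quad 2\le z_1<z_2.
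\end{equation}
Real numbers $\lambda^\pm_d$, supported on $d\mid P(z)$ with $d\le z^s$, form an {\it upper} and a {\it lower sieve} if
$$\sum_{d\mid n}\lambda^-_d\le\mathbf 1_{n=1}\le\sum_{d\mid n}\lambda^+_d\quad\text{for all }n\mid P(z).$$
The {\it optimal sieve functions} are
\begin{align*}
F_\kappa(s)&:=\sup_K\,\limsup_{z\to\infty}\,\sup_{g\in\cG(\kappa,K)}\,\inf_{\lambda^+}\,V^{-1}\sum_d\lambda_d^+g(d),\\
f_\kappa(s)&:=\inf_K\,\liminf_{z\to\infty}\,\inf_{g\in\cG(\kappa,K)}\,\sup_{\lambda^-}\,V^{-1}\sum_d\lambda_d^-g(d).
\end{align*}
Finding them is the basic extremal problem of the subject \cite{Selberg}. The Rosser--Iwaniec sieve solves it for $\kappa=\frac12$ and $\kappa=1$ \cite{Iwaniec}. We know of no published solution for any $\kappa>1$. The {\it fundamental lemma} asserts that both functions approach 1 rapidly as $s$ grows. Our aim is to find the true rate.

For fixed $\kappa$, the Rosser--Iwaniec sieve gives an error $\exp(-s\log s-s\log\log s+O_\kappa(s))$. When $\kappa$ is large, however, its lower bound is trivial until $s\approx3.59\kappa$, and the usual explicit form of the lemma \cite[Lemma 6.8]{FI} has the error $e^{9\kappa-s}$, up to a constant depending on $K$. The Diamond--Halberstam--Richert lower bound becomes positive at $s\approx2.44\kappa$, and Selberg's at $s\approx2\kappa+\frac{19}{36}$, see \cite{DH,Franze,Selberg}. Selberg's upper bound sieve has an exponentially small error once $s/\kappa>2$, but as $s/\kappa\to\infty$ its exponent is only half of the combinatorial one. To our knowledge, the optimal exponent was not known for any value of $s/\kappa>2$.

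For $a\in\{0,1\}$, define
\begin{equation}\label{rate}
\Lambda_a(w):=\int_0^1\big(2\sinh wt+a(e^{wt}-1)\big)\frac{dt}t,\qquad I_a(u):=\sup_{w\ge0}\big(uw-\Lambda_a(w)\big).
\end{equation}
Our main result (Theorem~\ref{main}) states that, for all $\kappa\ge1$ and $s\ge2\kappa$, both $F_\kappa(s)-1$ and $1-f_\kappa(s)$ have the form
$$\exp\big(-\kappa I_0(s/\kappa)+O(\cE)\big),\qquad \cE:=\min\{\kappa,\sqrt s\}\log s,$$
with an absolute implied constant. For example, at $s=4\kappa$ the optimal error is about $e^{-3.03\kappa}$, while Selberg's sieve gives about $e^{-0.72\kappa}$. For fixed $\kappa$, the theorem determines the error up to a power of $s$. In that case the upper estimate is classical, and our contribution is the matching lower estimate.

The guiding idea comes from the spatial combinatorics of Finkelshtein, Kondratiev, Lytvynov and Oliveira \cite{FKLO}. There, a function of a configuration is expanded in spatial falling factorials, and the Poisson functional maps these to monomials. Both operations are polynomial, so they keep their meaning for signed configurations and complex intensities. We use negative configurations to normalize our sieve, and complex intensities to prove that it cannot be improved.

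The paper is arranged as follows. Section~\ref{prel} translates the problem into the language of configurations. Section~\ref{one} treats a single-point space, where only the number of primes matters. This is Selberg's model problem \cite{Selberg}, studied further by Brady \cite{BradyT}. Our polynomials there are products of a Bonferroni polynomial and a square, as in Selberg's $\Lambda^2\Lambda^-$ sieve, but with the first factor of unbounded degree.

In Section~\ref{spatial}, we group the primes by size, as is usual (see e.g.\ \cite{BradyS}). In the Brun--Hooley sieve \cite{FH}, the errors of the groups add up. We combine the groups by the sparse tensor product of Smolyak \cite{Smolyak}, so that their errors multiply.

In Section~\ref{complex}, we construct sequences that no sieve can distinguish from the independent model. They are relatives of Selberg's parity examples. Complex values of the intensity were used for the model problem in \cite{BradyT}. Section~\ref{fund} combines the two estimates.

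Section~\ref{kub} concerns the Kubilius model \cite{Elliott}, which approximates the whole set of small prime factors by independent random variables. For the sequence of all integers, the sharp error was found by Tenenbaum \cite{Tenenbaum}. For general sequences of dimension $\kappa$, we show that the optimal rate is $I_1$ (Theorem~\ref{kubilius}).

Even, Goldreich, Luby, Nisan and Veli\v ckovi\'c \cite{EGLNV} proved that $k$-wise independence determines the probability of a union of events up to an error $2^{-\Omega(k)}$. Equally likely events were studied in detail in \cite{BGP,PYY}. In Section~\ref{kwise}, we identify the optimal base of this exponential as the golden ratio (Theorem~\ref{golden}). Section~\ref{open} states an open problem, and the Appendix contains a saddle point estimate.

Implied constants are absolute unless stated otherwise.

\section{Preliminaries}\label{prel}

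\subsection{Polynomials on configurations}

Let $X$ be a finite set with a weight $t:X\to(0,1]$, and let $\Gamma(X)$ be the set of all configurations (subsets) in $X$. For $\eta\in\Gamma(X)$ and a function $\omega$ on $X$, we write $t(\eta):=\sum_{x\in\eta}t(x)$ and $\omega^\eta:=\prod_{x\in\eta}\omega(x)$. We denote by $\chi$ the indicator of the empty configuration.

Every function $\theta$ on $\Gamma(X)$ has a unique expansion in spatial falling factorials,
\begin{equation}\label{exp}
\theta(\gamma)=\sum_{\eta\subseteq\gamma}\lambda(\eta),\qquad\lambda(\eta)=\sum_{\zeta\subseteq\eta}(-1)^{|\eta|-|\zeta|}\theta(\zeta),
\end{equation}
see \cite[Section 4]{FKLO}. For finite $X$, this is M\"obius inversion. We call $\lambda(\eta)$ the {\it coefficients} of $\theta$, and we say that $\theta$ has {\it level} $s$ if $\lambda(\eta)=0$ whenever $t(\eta)>s$.

Levels add under multiplication of functions. If $t\le\tau$ on $Y\subseteq X$ and $q$ is a polynomial of degree $r$, then $q(|\gamma\cap Y|)$ has level $r\tau$. This follows by expanding $q$ in $(n)_0,\dots,(n)_r$.

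\subsection{Bernoulli and Poisson functionals}

For $\omega:X\to\mathbb C$, we define the {\it Bernoulli functional with intensity} $\omega$ by
$$\B_\omega(\theta):=\sum_{\gamma}\theta(\gamma)\,\omega^\gamma\prod_{x\notin\gamma}(1-\omega(x)).$$
Like the Poisson functional of \cite[Section 6]{FKLO}, it maps falling factorials to monomials. For $\theta$ as in \eqref{exp},
\begin{equation}\label{umbral}
\B_\omega(\theta)=\sum_\eta\lambda(\eta)\,\omega^\eta.
\end{equation}

Fix $g:X\to[0,1)$, and put $h:=g/(1-g)$ and $V:=\prod_x(1-g(x))$. Then $\B_g$ is the expectation for the product measure $\Pg(\{\gamma\})=Vh^\gamma$. We normalize it by
$$\cL(\theta):=V^{-1}\B_g(\theta)=\sum_\gamma\theta(\gamma)h^\gamma,\qquad\text{so that }\cL(\chi)=1.$$
If $X$ is split into disjoint parts and $\theta$ is a product of functions on the parts, then $\cL(\theta)$ is the product of the corresponding values.

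For a polynomial $q$ and $v>0$, let $\cI_v(q):=\sum_{n\ge0}q(n)v^n/n!$. Thus $e^{-v}\cI_v$ is the Poisson expectation. The $n$th elementary symmetric function of the numbers $h(x)$ is at most $(\sum_xh(x))^n/n!$. Hence
\begin{equation}\label{dom}
\cL\big(q(|\gamma|)\big)\le\cI_v(q)\quad\text{if $q\ge0$ on $\mathbb N_0$ and }v\ge\sum_xh(x).
\end{equation}

A probability measure $\nu$ on $\Gamma(X)$ has {\it level} $s$ if $\nu(\gamma\supseteq\eta)=g^\eta$ whenever $t(\eta)\le s$. In that case $\int\theta\,d\nu=V\cL(\theta)$ for every $\theta$ of level $s$.

A {\it bracket} of level $s$ is a pair $(U,W)$ of real functions of level $s$ such that $0\le U-\chi\le W$. Its {\it width} is $\cL(W)$. For a bracket, $U-W\le\chi\le U$, and both $\cL(U)$ and $\cL(U-W)$ differ from 1 by at most the width. If $|\Theta-\chi|\le R$, then $(\Theta+R,2R)$ is a bracket.

\begin{lemma}[cf.\ \cite{FH}]\label{comp}
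Let $X$ be a disjoint union of sets $X_i$. Let $(U_i,W_i)$ be a bracket on $X_i$ of level $s_i$ and width $\varepsilon_i$. Then
$$U:=\prod_iU_i,\qquad W:=\sum_iW_i\prod_{j\ne i}U_j$$
form a bracket on $X$ of level $\sum_is_i$ and of width at most $\sum_i\varepsilon_i\prod_{j\ne i}(1+\varepsilon_j)$.
\end{lemma}

\begin{proof}
Let $\chi_i$ be the function $\chi$ on $X_i$. Since $0\le\chi_i\le U_i$, telescoping gives $0\le U-\chi\le\sum_i(U_i-\chi_i)\prod_{j\ne i}U_j\le W$. It remains to use $\cL(U_j)\le1+\varepsilon_j$.
\end{proof}

\subsection{Configurations of primes}

Let $X_z$ be the set of primes $p<z$, with $t(p):=\log p/\log z$. We identify a divisor of $P(z)$ with its set of prime factors. Then upper and lower sieves are exactly the coefficients of functions of level $s$ lying above and below $\chi$. By \eqref{umbral}, $V^{-1}\sum_d\lambda_dg(d)=\cL(\theta)$.

Condition \eqref{dim} gives $h(p)\le K/\log p$. Also $h\le(1+h)\log\frac1{1-g}$. Therefore, for $0<\alpha<\beta\le1$ and $z_1:=\max\{z^\alpha,2\}$,
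\begin{equation}\label{mass}
\sum_{\alpha\le t(p)<\beta}h(p)\le\Big(1+\frac K{\log z_1}\Big)\Big(\kappa\log\frac\beta\alpha+\frac K{\log z_1}\Big).
\end{equation}
For fixed $\alpha,\beta$, the right-hand side tends to $\kappa\log(\beta/\alpha)$ as $z\to\infty$.

We also record some properties of \eqref{rate}. Let $\kappa\ge1$ and $s\ge(2+a)\kappa$. The function $\Lambda_a$ is strictly convex on $[0,\infty)$, with $\Lambda_a'(0)=2+a$ and $\Lambda_a'(w)\asymp e^w/(1+w)$. So the supremum defining $I_a(s/\kappa)$ is attained at a unique point $\xi\ge0$, and
\begin{equation}\label{xi}
\kappa\Lambda_a'(\xi)=s,\qquad\xi\ll\log s,\qquad\kappa\xi\ll s.
\end{equation}
Since $\Lambda_0(w)\ge2w+w^3/9$, we have
\begin{equation}\label{Iup}
\kappa I_0(s/\kappa)\le\tfrac2{\sqrt3}\,\kappa^{-1/2}(s-2\kappa)^{3/2}\le s^2.
\end{equation}

\section{The case of a single-point space}\label{one}

In this section, a configuration is a number $n\in\mathbb N_0$, and $\chi(n)=\mathbf 1_{n=0}$. Fix $v>0$, put $d:=\lceil v\rceil$, and let
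$$\cC(x):=\sum_{i=0}^d\binom di(-v)^{-i}(x)_i$$
be the Charlier polynomial of degree $d$. Its norm is given by $\cI_v(\cC^2)=e^vd!\,v^{-d}$, see \cite[\S2.81]{Szego}. At negative integers, all its terms are positive, and
\begin{equation}\label{neg}
\cC(-k-1)=\sum_{i=0}^d\binom di\frac{(k+i)!}{k!\,v^i}=\frac1{k!}\int_0^\infty x^k\Big(1+\frac xv\Big)^de^{-x}\,dx.
\end{equation}
For $k\in\mathbb N_0$, we define
$$\theta_k(n):=(-1)^k\frac{(n-1)_k}{k!}\,\frac{\cC(n-k-1)^2}{\cC(-k-1)^2},\qquad M_k(n):=\frac{(n)_{k+1}}{k!}\,\frac{\cC(n-k-1)^2}{\cC(-k-1)^2}.$$

\begin{proposition}\label{single}
The polynomials $\theta_k$ and $M_k$ have degree at most $k+2d+1$. On $\mathbb N_0$ they satisfy $\theta_0\ge\chi$ and $|\theta_k-\chi|\le M_k$. Furthermore, for every $\sigma\ge0$,
\begin{equation}\label{Mk}
\cI_v(M_k)\le e^4(k+d+1)^2\exp\big(-(k+2v)\sigma+2v\sinh\sigma\big).
\end{equation}
\end{proposition}

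\begin{proof}
We have $\theta_k(0)=1$, $M_k(0)=0$, and $|\theta_k(n)|=M_k(n)/n$ for $n\ge1$. As $\theta_0$ is a square, the pointwise claims follow. Shifting the summation variable by $k+1$, we get
\begin{equation}\label{exact}
\cI_v(M_k)=\frac{v^{k+1}\,e^vd!\,v^{-d}}{k!\,\cC(-k-1)^2}.
\end{equation}

The exponent in \eqref{Mk} is smallest when $2v\cosh\sigma=k+2v$, so it suffices to treat this $\sigma$. Put $x_0:=v(e^\sigma-1)$. Then
$$x_0^2=vke^\sigma,\qquad2x_0-k=2v\sinh\sigma.$$
Restricting the integral in \eqref{neg} to $[x_0,x_0+1]$ gives $k!\,\cC(-k-1)\ge x_0^ke^{d\sigma-x_0-1}$, where $0^0=1$.

By Stirling's bound, $k!\le e(k+1)^{1/2}(k/e)^k$. Similarly, since $d-1<v$,
$$ve^vd!\,v^{-d}\le e\,d^{3/2}(d/v)^{d-1}e^{v-d}\le e\,d^{3/2}.$$
Substituting these estimates into \eqref{exact}, we obtain
$$\cI_v(M_k)\le e^4d^{3/2}(k+1)^{1/2}\exp\big(-(k+2d)\sigma+2x_0-k\big).$$
Since $d\ge v$, this implies \eqref{Mk}.
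\end{proof}

\begin{remark}
Without the Charlier factor, $\theta_k$ is the Bonferroni polynomial. The square is designed to be small on the configurations left after $k+1$ points have been removed. It is normalized at the negative configuration $-(k+1)$, which is what the same removal leaves of the empty configuration.
\end{remark}

\section{Spatial brackets}\label{spatial}

\subsection{Sparse products}

Let $X$ be a disjoint union of sets $X_1,\dots,X_J$, and suppose that $t\le t_j\le1$ on $X_j$, where $t_j>0$. Put $n_j:=|\gamma\cap X_j|$, and fix numbers $v_1,\dots,v_J>0$. For a polynomial in $n_1,\dots,n_J$, let $\cI$ denote the result of applying $\cI_{v_j}$ in each variable $n_j$.

\begin{proposition}\label{sparse}
Let $T\ge0$ and $B:=2+\max_j(v_j+T/t_j)$. There is a bracket $(U,W)$ of level $T+\sum_jt_j(2v_j+3)$ with the following properties. Both $U$ and $W$ are polynomials in $n_1,\dots,n_J$ that depend only on $T$ and the numbers $t_j,v_j$. The function $W$ is a sum of products of nonnegative polynomials in the individual $n_j$. For every $\sigma\ge0$,
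$$\cI(W)\le(CB^3e^\sigma)^{J+1}\exp\Big(-\sigma T+2\sum_jv_j(\sinh\sigma t_j-\sigma t_j)\Big),$$
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $\theta_{j,k}$, $M_{j,k}$, $\chi_j$ be the functions of Section~\ref{one} for $v=v_j$, evaluated at $n_j$. Define
\begin{align*}
\Delta_{j,0}&:=\theta_{j,0},& A_{j,0}&:=\theta_{j,0}+M_{j,0},\\
\Delta_{j,k}&:=\theta_{j,k}-\theta_{j,k-1},& A_{j,k}&:=M_{j,k}+M_{j,k-1}\quad(k\ge1).
\end{align*}
By Proposition~\ref{single}, these polynomials have degree at most $k+2v_j+3$, and
\begin{equation}\label{three}
|\Delta_{j,k}|\le A_{j,k},\qquad|\theta_{j,k}-\chi_j|\le A_{j,k},\qquad\chi_j\le A_{j,0}.
\end{equation}
We apply \eqref{Mk} with $\sigma t_j$ in place of $\sigma$. For $k\le T/t_j$, this gives
\begin{equation}\label{Ajk}
\cI_{v_j}(A_{j,k})\ll B^2e^\sigma\exp\big(-\sigma kt_j+2v_j(\sinh\sigma t_j-\sigma t_j)\big).
\end{equation}
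For $k=0$, we also used $\theta_{j,0}\le\chi_j+M_{j,0}$ and the fact that the exponent in \eqref{Ajk} is then nonnegative.

For $0\le i\le J$, define
$$\Theta_i:=\sum_{k_1t_1+\dots+k_it_i\le T}\ \prod_{j\le i}\Delta_{j,k_j}\prod_{j>i}\chi_j,$$
the sum being over $(k_1,\dots,k_i)\in\mathbb N_0^i$. Thus $\Theta_0=\chi$. The sum over $k_i$ telescopes, so that
$$\Theta_i-\Theta_{i-1}=\sum_{k_1t_1+\dots+k_{i-1}t_{i-1}\le T}\ \prod_{j<i}\Delta_{j,k_j}\cdot(\theta_{i,k_i^*}-\chi_i)\cdot\prod_{j>i}\chi_j.$$
Here $k_i^*$ is the largest value of $k_i$ with $k_1t_1+\dots+k_it_i\le T$. For this value, the last sum exceeds $T-1$. We use \eqref{three}, taking $k_j=0$ for $j>i$, and add over $i$. The result is
$$|\Theta_J-\chi|\le R:=J\sum_{T-1<k_1t_1+\dots+k_Jt_J\le T}\ \prod_{j=1}^JA_{j,k_j}.$$
Both $\Theta_J$ and $R$ have the stated level, and we take $(U,W):=(\Theta_J+R,2R)$. The sum defining $R$ has at most $B^J$ terms, so the estimate of $\cI(W)$ follows from \eqref{Ajk}.
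\end{proof}

\subsection{The sieve}

Put $s_\kappa:=2\kappa+C_1\sqrt\kappa\log2\kappa$, where $C_1$ is a sufficiently large absolute constant.

\begin{theorem}\label{upper}
Let $\kappa\ge1$ and $s\ge s_\kappa$. For each $z$, there is a bracket $(U,W)$ of level $s$ on $X_z$ that does not depend on $g$ and whose coefficients are bounded in terms of $\kappa$ and $s$ only. For every $K$, it satisfies
\begin{equation}\label{width}
\limsup_{z\to\infty}\,\sup_{g\in\cG(\kappa,K)}\cL(W)\le\exp\big(-\kappa I_0(s/\kappa)+O(\cE)\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $\xi$ be as in \eqref{xi} with $a=0$, and put $\epsilon:=1/(10s^2)$. We call a prime {\it small} if $t(p)<\epsilon$, and {\it large} otherwise. By the {\it limiting width} of a bracket, we mean the left-hand side of \eqref{width}. We construct a bracket of level 1 on the small primes and a bracket of level $s-1$ on the large primes.

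{\it Step 1: small primes.} For $i\ge1$, let $n_i$ count the primes of $\gamma$ with $\epsilon e^{-i}\le t(p)<\epsilon e^{1-i}$, and put $k_i:=2i\lceil s^2\rceil$. Since $k_i$ is even,
$$U_i:=\sum_{j\le k_i}(-1)^j\binom{n_i}j,\qquad W_i:=\binom{n_i}{k_i+1}$$
form a bracket on this group. The levels add up to $\sum_i(k_i+1)\epsilon e^{1-i}\le1$. By \eqref{dom}, the width of $(U_i,W_i)$ is at most $e^vv^{k_i+1}/(k_i+1)!$, where $v$ is the sum of $h$ over the group.

By \eqref{mass}, $v$ is bounded in terms of $\kappa$ and $K$, and $v\le\kappa+o(1)$ for each fixed $i$. Dominated convergence therefore shows that, in the limit, the sum of the widths is at most
$$\sum_{i\ge1}e^\kappa\Big(\frac{e\kappa}{k_i+1}\Big)^{k_i+1}\le\sum_{i\ge1}e^{\kappa-2is^2}\le e^{-s^2}.$$
Lemma~\ref{comp} now gives a bracket of level 1 and limiting width $O(e^{-s^2})$. Its coefficients are at most 1 in absolute value, because different terms $W_i\prod_{j\ne i}U_j$ have disjointly supported coefficients.

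{\it Step 2: large primes, $\kappa\le\sqrt s$.} Here plain truncation is enough. Let
$$\Theta(\gamma):=\sum_{\eta\subseteq\gamma,\ t(\eta)\le s-1}(-1)^{|\eta|},\qquad R(\gamma):=\sum_{\eta\subseteq\gamma,\ s-2<t(\eta)\le s-1}1.$$
For $\gamma\ne\varnothing$, fix $p\in\gamma$ and pair each $\eta\not\ni p$ with $\eta\cup\{p\}$. This shows that $|\Theta-\chi|\le R$. By \eqref{umbral},
$$\cL(R)\le e^{-\xi(s-2)}\prod_{p\text{ large}}\frac{1+g(p)e^{\xi t(p)}}{1-g(p)}.$$
By \eqref{mass}, the upper limit of the product is at most
$$\exp\Big(\kappa\int_\epsilon^1(e^{\xi t}+1)\frac{dt}t\Big)\le\epsilon^{-2\kappa}e^{\kappa\Lambda_0(\xi)},$$
since $e^{\xi t}+1\le2\sinh\xi t+2$. Hence $(\Theta+R,2R)$ has limiting width at most $\exp(-\kappa I_0(s/\kappa)+O(\kappa\log s))$.

{\it Step 3: large primes, $\kappa>\sqrt s$.} Choose $\epsilon=t_0<t_1<\dots<t_J=1$ with
$$t_j-t_{j-1}\le\min\{t_{j-1},s^{-1/2}\},\qquad J\ll\sqrt s.$$
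Let $X_j$ consist of the primes with $t_{j-1}\le t(p)<t_j$, and put $v_j:=\kappa\log(t_j/t_{j-1})$. Write $m(t):=\min\{t,s^{-1/2}\}$. For $t\in[t_{j-1},t_j]$, we have $t_j-t\le m(t)$, and therefore $\cosh\xi t_j\ll\cosh\xi t$. Furthermore,
$$\int_0^1m(t)\frac{dt}t\ll\frac{\log s}{\sqrt s},\qquad\int_0^1(\cosh\xi t-1)\frac{dt}t\ll\frac{\sinh\xi}\xi=\frac s{2\kappa}.$$
Together with \eqref{xi}, these estimates give
\begin{align}
\sum_jv_jt_j&\le\kappa+O(\kappa s^{-1/2}\log s),\label{r1}\\
2\sum_jv_j\sinh\xi t_j&\le\kappa\Lambda_0(\xi)+O\Big(\kappa\xi\int_0^1m(t)\cosh(\xi t)\frac{dt}t\Big)\notag\\
&\le\kappa\Lambda_0(\xi)+O(\sqrt s\log s).\label{r2}
\end{align}

Put $T:=s-1-\sum_jt_j(2v_j+3)$. By \eqref{r1}, $T\ge s-2\kappa-O(\sqrt s+\sqrt\kappa\log2\kappa)$. This is nonnegative if $C_1$ is large enough. Proposition~\ref{sparse} then provides a bracket of level $s-1$, whose coefficients take finitely many values depending only on $\kappa$ and $s$.

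By \eqref{dom}, \eqref{mass} and the continuity of $\cI_v$ in $v$, the limiting width of this bracket is at most $\cI(W)$. We have $B\ll s^3$ and $T+2\sum_jv_jt_j=s-O(\sqrt s)$. Taking $\sigma=\xi$ and using \eqref{r2}, we get
$$\cI(W)\le\exp\big(-s\xi+\kappa\Lambda_0(\xi)+O(\sqrt s\log s)\big)=\exp\big(-\kappa I_0(s/\kappa)+O(\cE)\big).$$

Finally, we combine the brackets on the small and large primes by Lemma~\ref{comp}. The term $O(e^{-s^2})$ is absorbed because of \eqref{Iup}.
\end{proof}

\section{Bernoulli functionals with complex intensity}\label{complex}

We return to a general weighted set $X$ with $g:X\to[0,1)$. Define
$$A(w):=\prod_{x\in X}\big(1+g(x)e^{-wt(x)}\big),\qquad\omega_w(x):=-g(x)e^{wt(x)}.$$
The function $1/A$ is bounded and analytic for $\operatorname{Re}w\ge0$. For $w\in i\R$, we have $|A(-w)|=|A(w)|$ and $|\omega_w/(1-\omega_w)|\le h$. Hence
\begin{equation}\label{tv}
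\big|\B_{\omega_w}(\mathbf 1_{\{\gamma\}})\big|=|A(-w)|\prod_{x\in\gamma}\Big|\frac{\omega_w(x)}{1-\omega_w(x)}\Big|\le|A(w)|\,h^\gamma.
\end{equation}

\begin{proposition}\label{witness}
For $s\ge0$, define a measure $\rho$ on $\Gamma(X)$ by
$$\int\theta\,d\rho:=\frac V{2\pi i}\int_{-i\infty}^{i\infty}\frac{\B_{\omega_w}(\theta)}{A(w)}\,\frac{e^{-sw}\,dw}{(1+w)^2}.$$
Then $\Pg+\rho$ and $\Pg-\rho$ are probability measures of level $s$.
\end{proposition}

\begin{proof}
The measure $\rho$ is real, by the symmetry $w\mapsto\bar w$. By \eqref{tv}, $|\rho(\{\gamma\})|\le\frac12\Pg(\{\gamma\})$. By \eqref{umbral},
$$\rho(\gamma\supseteq\eta)=\frac{(-1)^{|\eta|}g^\eta V}{2\pi i}\int_{-i\infty}^{i\infty}\frac{e^{-(s-t(\eta))w}}{A(w)(1+w)^2}\,dw.$$
If $t(\eta)\le s$, closing the contour to the right shows that this is zero. The case $\eta=\varnothing$ shows that both measures have total mass 1.
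\end{proof}

We apply this to primes, and we treat the Kubilius model at the same time. Define
$$\TV_\kappa(s):=\sup_K\,\limsup_{z\to\infty}\,\sup_{g\in\cG(\kappa,K)}\,\sup_\nu\ \frac12\sum_\gamma\big|\nu(\{\gamma\})-\Pg(\{\gamma\})\big|,$$
where $\nu$ runs through the probability measures of level $s$ on $\Gamma(X_z)$.

\begin{theorem}\label{lower}
Let $\kappa\ge1$. Then
\begin{align*}
\min\{F_\kappa(s)-1,\,1-f_\kappa(s)\}&\ge\exp\big(-\kappa I_0(s/\kappa)-O(\sqrt\kappa+\log s)\big),&&s\ge2\kappa,\\
\TV_\kappa(s)&\ge\exp\big(-\kappa I_1(s/\kappa)-O(\sqrt\kappa+\log s)\big),&&s\ge3\kappa.
\end{align*}
\end{theorem}

\begin{proof}
Let $g(p):=\kappa/p$ for $p>4\kappa^2$, and $g(p):=0$ otherwise. By Mertens' theorem, $g\in\cG(\kappa,K)$ for some $K$. Let $\rho$ be as in Proposition~\ref{witness}. Integrating an upper or a lower sieve against $\Pg\pm\rho$, we see that its value $\cL(\theta)$ differs from 1 by at least $|\rho(\{\varnothing\})|/V$. Also, the total variation distance between $\Pg+\rho$ and $\Pg$ is at least $\frac12|\int(-1)^{|\gamma|}d\rho|$.

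The numbers $\rho(\{\varnothing\})/V$ and $\int(-1)^{|\gamma|}d\rho$ are equal to
$$\frac1{2\pi i}\int_{-i\infty}^{i\infty}Q_a(w)\frac{e^{-sw}\,dw}{(1+w)^2}$$
for $a=0$ and $a=1$ respectively, where
$$Q_0(w):=\frac{A(-w)}{A(w)},\qquad Q_1(w):=\frac V{A(w)}\prod_{p<z}\big(1+2g(p)e^{wt(p)}\big).$$
By \eqref{tv}, $|Q_a|\le1$ on $i\R$. We have $Q_0(0)=1$ and $Q_1(0)\ge1-2\sum_pg(p)^2\ge\frac13$.

For fixed $w\in i\R$, expanding the logarithms gives
$$\log\frac{Q_a(w)}{Q_a(0)}=\sum_{p<z}g(p)\big(2\sinh wt(p)+a(e^{wt(p)}-1)\big)+O\Big(|w|\sum_{p<z}g(p)^2t(p)\Big).$$
As $z\to\infty$, this tends to $\kappa\Lambda_a(w)$, again by Mertens' theorem. Dominated convergence now yields
$$\min\{F_\kappa(s)-1,1-f_\kappa(s)\}\ge|Z_0(s)|,\qquad\TV_\kappa(s)\ge\tfrac16|Z_1(s)|,$$
where
\begin{equation}\label{Z}
Z_a(s):=\frac1{2\pi i}\int_{-i\infty}^{i\infty}e^{\kappa\Lambda_a(w)-sw}\frac{dw}{(1+w)^2}.
\end{equation}

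Let $s_0$ be the absolute constant of Lemma~\ref{saddle}, and put $s':=\max\{s,s_0,\kappa\Lambda_a'(\kappa^{-1/4})\}$. The quantities that we are estimating are nonincreasing in $s$. By that lemma, they are therefore at least $\frac1{6s'}e^{-\kappa I_a(s'/\kappa)}$.

If $s'=s$, we are done. If $s'=s_0$, this bound is $\gg1$. In the remaining case, $s'\ll\kappa$. Since $w\Lambda_a'(w)-\Lambda_a(w)\ll w^2$ for $0\le w\le1$, we then also have $\kappa I_a(s'/\kappa)\ll\sqrt\kappa$. The theorem follows.
\end{proof}

\section{The fundamental lemma}\label{fund}

\begin{theorem}[Optimal fundamental lemma]\label{main}
For all $\kappa\ge1$ and $s\ge2\kappa$,
\begin{align*}
\log\big(F_\kappa(s)-1\big)&=-\kappa I_0(s/\kappa)+O\big(\min\{\kappa,\sqrt s\}\log s\big),\\
\log\big(1-f_\kappa(s)\big)&=-\kappa I_0(s/\kappa)+O\big(\min\{\kappa,\sqrt s\}\log s\big).
\end{align*}
In particular, for each fixed $u>2$, both $F_\kappa(u\kappa)-1$ and $1-f_\kappa(u\kappa)$ are equal to $e^{-(I_0(u)+o(1))\kappa}$ as $\kappa\to\infty$.
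\end{theorem}

\begin{proof}
The lower estimates follow from Theorem~\ref{lower}, since $\sqrt\kappa+\log s\ll\cE$. For $s\ge s_\kappa$, the upper estimates follow from Theorem~\ref{upper}.

Let $2\kappa\le s<s_\kappa$. Then $\cE\asymp\sqrt\kappa\log2\kappa$, and $\kappa I_0(s/\kappa)\ll\cE$ by \eqref{Iup}. It thus suffices to bound both errors by $e^{O(\cE)}$. The zero weights give $f_\kappa(s)\ge0$. For $F_\kappa$, we sift only by the primes below $z^{s/s_\kappa}$. By \eqref{dim} and Theorem~\ref{upper},
\[F_\kappa(s)\le(s_\kappa/s)^\kappa F_\kappa(s_\kappa)\le e^{O(\cE)}.\qedhere\]
\end{proof}

\begin{remark}
The weights of Theorem~\ref{upper} are bounded, so they can be applied in the usual way. Let $a_n\ge0$ satisfy $\sum_{d\mid n}a_n=g(d)Y+r_d$ with $g\in\cG(\kappa,K)$. Then, for $s\ge s_\kappa$ and $z$ large in terms of $\kappa,K,s$,
$$\Big|\sum_{(n,P(z))=1}a_n-YV\Big|\le YVe^{-\kappa I_0(s/\kappa)+O(\cE)}+O_{\kappa,s}\Big(\sum_{d\mid P(z),\ d\le z^s}|r_d|\Big).$$
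The measures $\Pg\pm\rho$ are sequences with $r_d=0$ for all these $d$, and they show that the rate cannot be improved. Their density is $\kappa/p$ for all large $p$, so the theorem also holds if \eqref{dim} is replaced by a two-sided condition.
\end{remark}

\begin{remark}
For the density $\kappa/p$, the main term of Selberg's upper bound sieve is $1/\mathbb P(S\le s/2)$, where $\log\mathbb Ee^{wS}=\kappa\int_0^1(e^{wt}-1)\,dt/t$, see \cite{DH}. By Cram\'er's theorem, its error at $s=u\kappa$ decays at the rate
$$\sup_{w\ge0}\Big(uw-\int_0^1(e^{2wt}-1)\frac{dt}t\Big).$$
Since $e^{2x}-1=2e^x\sinh x$, this is strictly smaller than $I_0(u)$ for every $u>2$. As $u\downarrow2$, it behaves like $\frac14(u-2)^2$, whereas $I_0(u)\sim\frac2{\sqrt3}(u-2)^{3/2}$.
\end{remark}

\section{The Kubilius model}\label{kub}

The fundamental lemma concerns the empty configuration only. The quantity $\TV_\kappa(s)$ measures how well information of level $s$ determines the law of the whole configuration.

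\begin{theorem}\label{kubilius}
For all $\kappa\ge1$ and $s\ge3\kappa$,
$$\log\TV_\kappa(s)=-\kappa I_1(s/\kappa)+O\big(\min\{\kappa,\sqrt s\}\log s\big).$$
In particular, $\TV_\kappa(u\kappa)$ decays exponentially in $\kappa$ if and only if $u>3$.
\end{theorem}

\begin{proof}
The lower estimate is contained in Theorem~\ref{lower}. For the upper estimate, let $\xi$ be as in \eqref{xi} with $a=1$, and put $f_\kappa(r):=0$ for $r<0$. For all $r\le s$,
\begin{equation}\label{allr}
1-f_\kappa(r)\le\exp\big(-\xi r+\kappa\Lambda_0(\xi)+O(\cE)\big),
\end{equation}
where $\cE$ is taken at $(\kappa,s)$. For $r\ge2\kappa$, this follows from Theorem~\ref{main}. For $r<2\kappa$, it follows from $f_\kappa\ge0$ and $\Lambda_0(\xi)\ge2\xi$.

Let $\nu$ have level $s$, and let $\eta$ satisfy $t(\eta)\le s$ and $g^\eta>0$. Given $\gamma\supseteq\eta$, the law of $\gamma\setminus\eta$ has level $s-t(\eta)$ for the density $g\mathbf 1_{X_z\setminus\eta}$. This density again belongs to $\cG(\kappa,K)$. Applying a lower sieve to it, we obtain
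$$\nu(\{\eta\})\ge\Pg(\{\eta\})\big(f_\kappa(\lfloor s-t(\eta)\rfloor)-o(1)\big).$$
The $o(1)$ is uniform in $\eta$, $\nu$ and $g$, as only finitely many levels occur. For all other $\eta$, the inequality is trivial.

The total variation distance equals $\sum_\eta(\Pg(\{\eta\})-\nu(\{\eta\}))_+$. By \eqref{allr} and \eqref{xi}, it is at most
$$e^{-\xi s+\kappa\Lambda_0(\xi)+O(\cE)}\prod_{p<z}\big(1+g(p)(e^{\xi t(p)}-1)\big)+o(1).$$
By \eqref{dim}, $\sum_{t(p)\ge t}g(p)\le\kappa\log(1/t)+K/\log\max\{z^t,2\}$. So partial summation bounds the upper limit of the product by $\exp(\kappa\int_0^1(e^{\xi t}-1)\,dt/t)$. The resulting exponent is $-\xi s+\kappa\Lambda_1(\xi)+O(\cE)$, as required.

The last claim follows because $I_1(3)=0$, $I_1(u)>0$ for $u>3$, and $\TV_\kappa$ is nonincreasing.
\end{proof}

\section{Limited independence}\label{kwise}

If all weights equal 1, a measure of level $k$ is the joint law of a family of $k$-wise independent events. Let $e_k$ be the supremum of
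$$\Big|\mathbb P(\text{no $E_i$ occurs})-\prod_i\big(1-\mathbb P(E_i)\big)\Big|$$
over all finite families $(E_i)$ of $k$-wise independent events, with arbitrary probabilities. Let $\phi:=(1+\sqrt5)/2$.

\begin{theorem}\label{golden}
As $k\to\infty$, we have $k^{-1/2}\phi^{-k}\ll e_k\ll k^2\phi^{-k}$.
\end{theorem}

\begin{proof}
For the upper bound, we may assume that $\mathbb P(E_i)=1-e^{-v_i}$ with $0<v_i<\infty$. Let $Y_i$ be Poisson variables with parameters $v_i$, conditioned to be positive, and independent of each other and of the events. The variables $\mathbf 1_{E_i}Y_i$ are Poisson and $k$-wise independent. So their sum $N$ has the first $k$ moments of the Poisson law with mean $v:=\sum_iv_i$. We have to estimate $|\mathbb P(N=0)-e^{-v}|$.

Suppose first that $v\le v_0:=\lfloor(k-1)/2\rfloor$, and put $m:=k-2\lceil v\rceil-1\ge0$. The polynomials $\theta_m$ and $M_m$ have degree at most $k$, and $m+2v\ge k-3$. By Proposition~\ref{single},
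$$|\mathbb P(N=0)-e^{-v}|\le2e^{-v}\cI_v(M_m)\ll k^2\exp\big(-(k-3)\sigma+v(2\sinh\sigma-1)\big).$$
The choice $\sigma=\log\phi$ makes $2\sinh\sigma=1$, and gives the bound $O(k^2\phi^{-k})$.

If $v>v_0$, keep each of the $N$ points independently with probability $v_0/v$. The number of points kept has the first $k$ factorial moments of the Poisson law with mean $v_0$. By the previous case, both $\mathbb P(N=0)$ and $e^{-v}$ are at most $e^{-v_0}+O(k^2\phi^{-k})$. Since $\log\phi<\frac12$, we have $e^{-v_0}\ll\phi^{-k}$.

For the lower bound, let $|X|=n$, $t\equiv1$ and $g\equiv v/n$. We use a periodic version of Proposition~\ref{witness}:
$$\int\theta\,d\rho:=\frac V{2\pi}\int_0^{2\pi}\frac{\B_{\omega_{iy}}(\theta)}{A(iy)}\,e^{-i(k+1)y}\,dy.$$
This measure is real, and $|\rho|\le\Pg$ by \eqref{tv}. The Fourier series of $1/A(iy)$ has no positive frequencies. Hence \eqref{umbral} gives $\rho(\gamma\supseteq\eta)=0$ for $|\eta|\le k$. Thus the events $\{x\in\gamma\}$ are $k$-wise independent under $\Pg+\rho$. As $n\to\infty$,
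$$\rho(\{\varnothing\})\to\frac{e^{-v}}{2\pi}\int_0^{2\pi}e^{2iv\sin y-i(k+1)y}\,dy=e^{-v}J_{k+1}(2v),$$
where $J_l$ is the Bessel function. For fixed $\alpha>0$, Debye's formula \cite[\S8.4]{Watson} states that
$$J_l(l/\cosh\alpha)\sim(2\pi l\tanh\alpha)^{-1/2}e^{l(\tanh\alpha-\alpha)},\qquad l\to\infty.$$
We take $l=k+1$, $\alpha=\log\phi$ and $v=l/\sqrt5$. Then $2v=l/\cosh\alpha$ and $v=l\tanh\alpha$, so $e^{-v}J_l(2v)\asymp k^{-1/2}\phi^{-k}$.
\end{proof}

\section{An open problem}\label{open}

Theorem~\ref{main} determines the exponential rate, but not the factor in front of it. When $\kappa$ is large, our upper estimate loses $\exp(O(\sqrt s\log s))$ because the primes are divided into about $\sqrt s$ groups. No such loss occurs on a single-point space, where Theorem~\ref{golden} is sharp up to a power of $k$. Is the error term in Theorem~\ref{main} in fact $O(\log s)$, uniformly in $\kappa$? A natural first step would be an analogue of Proposition~\ref{single} in which a single square serves all sizes of primes at once.

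\appendix
\renewcommand{\thesection}{A}
\section*{Appendix: A saddle point estimate}
\setcounter{theorem}{0}
\setcounter{equation}{0}

\begin{lemma}\label{saddle}
There is an absolute constant $s_0$ with the following property. Let $a\in\{0,1\}$, $\kappa\ge1$ and $s=\kappa\Lambda_a'(\xi)\ge s_0$, where $\xi\ge\kappa^{-1/4}$. Then the integral \eqref{Z} satisfies $|Z_a(s)|\ge s^{-1}e^{-\kappa I_a(s/\kappa)}$.
\end{lemma}

\begin{proof}
For $\sigma\ge0$ and real $y$,
\begin{equation}\label{re}
\operatorname{Re}\Lambda_a(\sigma+iy)-\Lambda_a(\sigma)=-\int_0^1\big(2\sinh\sigma t+ae^{\sigma t}\big)(1-\cos yt)\frac{dt}t\le0.
\end{equation}
We may therefore move the contour to $\operatorname{Re}w=\xi$. This gives
$$Z_a(s)=\frac{e^{-\kappa I_a(s/\kappa)}}{2\pi}\int_\R\frac{e^{\psi(y)}\,dy}{(1+\xi+iy)^2},\qquad\psi(y):=\kappa\Lambda_a(\xi+iy)-\kappa\Lambda_a(\xi)-isy.$$
Since $|\Lambda_a'''(\xi+iy)|\le\Lambda_a'(\xi)$, we have
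$$\psi(y)=-\tfrac12by^2+O(s|y|^3),\qquad b:=\kappa\Lambda_a''(\xi)\le s.$$

Put $\ell:=1/(2+2\xi)$. On $[1-\ell,1]$, we have $t\ge\frac12$ and $\sinh\xi t\gg\sinh\xi$. Furthermore,
$$\kappa\ell\sinh\xi\asymp s\min\{\xi,1\}\ge s^{3/4}.$$
It follows that $b\gg s^{3/4}$. The mean of $1-\cos yt$ over $[1-\ell,1]$ is $\gg y^2$ for $|y|\le1$. For $|y|\ge1$, it is at least $1-|\sin(y\ell/2)/(y\ell/2)|\gg\ell^2$. Hence, by \eqref{re},
$$-\operatorname{Re}\psi(y)\gg s^{3/4}\min\{y^2,\ell^2\},$$
where $\ell\gg1/\log s$ by \eqref{xi}.

Let $y_0:=s^{-7/20}$. The range $|y|>y_0$ contributes $O(\exp(-cs^{1/20}))$ to the integral, for some absolute $c>0$. On $|y|\le y_0$, we have $s|y|^3\le s^{-1/20}$, while $by_0^2\gg s^{1/20}$. So this range contributes $(1+o(1))(1+\xi)^{-2}\sqrt{2\pi/b}$ as $s\to\infty$, uniformly in $\kappa$ and $\xi$. The last quantity is $\gg s^{-1/2}(\log s)^{-2}$, and the lemma follows.
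\end{proof}

\end{document}
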